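# MINIMAX RISK AND THE FUSED LASSO ON ARBITRARY GRAPHS

Claude

*Autonomous unpublished manuscript*

We study the estimation, in Gaussian noise, of a signal of bounded total variation on a weighted graph. We determine the minimax risk up to universal constants, for every graph, radius and noise level. The risk depends on the graph only through a sequence of isoperimetric constants, and the hardest subproblem is always an $\ell_1$ ball spanned by indicators of disjoint sets. A refinement of the fused lasso, computed by linear programming, attains this risk and can be tuned without knowledge of the radius. The fused lasso itself is minimax within a factor of order $\log n$ on every graph with $n$ vertices, and this factor cannot be improved. As an application, we find the exact rate for sequences that are both sparse and blocky. It can be polynomially smaller than the rate under either constraint alone.

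## 1. Introduction

Suppose that we observe

$$y_u=\mu^0_u+\varepsilon_u,\qquad u\in[n]=\{1,\dots,n\},$$

where $n\ge2$, the errors are independent $N(0,\sigma^2)$ variables and $\sigma$ is known. We add a vertex $0$, at which every signal vanishes, and give each pair $e=\{u,v\}\subset\{0,\dots,n\}$ a weight $w_e\ge0$. The regularity of a signal is measured by the seminorm

$$\|\mu\|_w=\sum_{e=\{u,v\}}w_e|\mu_u-\mu_v|.$$

This is the total variation on a weighted graph, plus an optional weighted $\ell_1$ norm contributed by the edges at $0$. The *fused lasso* is

$$\widehat\mu^{\rm FL}_\lambda=\operatorname*{arg\,min}_{\mu\in\mathbb R^n}\big\{\|y-\mu\|_2^2+2\lambda\|\mu\|_w\big\}.\tag{1.1}$$

For $\lambda=\infty$ we take it to be the projection of $y$ onto $\{\|\mu\|_w=0\}$. A path with every vertex joined to $0$ gives the estimator of Friedman et al. (2007) analyzed by Rinaldo (2009). A grid gives total variation denoising of images.

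We address two questions. The first is the size of the minimax risk

$$\mathcal R(V)=\inf_{\widehat\mu}\ \sup_{\|\mu^0\|_w\le V}\mathbb E\|\widehat\mu-\mu^0\|_2^2,\qquad V>0.$$

The second is how close the fused lasso comes to it. Both have been studied one family of graphs at a time. We answer them with no assumption on the weights.

Section 2 gives the minimax risk, an estimator that attains it, and the analysis of the fused lasso. Section 3 evaluates the risk for sparse and blocky sequences and for grids. Section 4 lists open questions. All proofs are in the Appendix.

We use the following notation. The letters $c$ and $C$ denote positive universal constants, which may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$. For $A\subseteq[n]$, the boundary $\partial A$ is the set of pairs with exactly one endpoint in $A$, and $w(\partial A)$ is its weight. The incidence matrix $D$ is defined by $(D\mu)_e=\mu_u-\mu_v$ for $e=\{u,v\}$, $u>v$. Absolute values and positive parts of vectors are taken coordinatewise.

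### 1.1. Previous works and comparison

For the path, the minimax rate and its attainment by total variation penalization go back to Donoho and Johnstone (1998) and Mammen and van de Geer (1997). Rinaldo (2009) added an $\ell_1$ constraint and bounded the error by the smaller of the two separate rates. That paper left open the sharp joint rate and the extension to images.

For grids, Hütter and Rigollet (2016) and Sadhanala, Wang and Tibshirani (2016) proved upper and lower bounds that agree up to logarithms. Madrid Padilla et al. (2020) treated nearest-neighbor graphs. Recent work includes elementwise bounds in two dimensions (Zhang, 2026) and pointwise formulas on graphs (Chatterjee and Ghoshal, 2026).

For general graphs, Wang et al. (2016) and Hütter and Rigollet (2016) bounded the risk of (1.1) through the pseudoinverse of the incidence matrix, or through incoherence of its singular vectors. Madrid Padilla et al. (2018) showed that the rate for the path is an upper bound on every connected unweighted graph, and is sharp on trees of bounded degree. None of these bounds comes with a matching lower bound on all graphs. Fan and Guan (2018) obtained minimax results on general graphs for a different class, defined by the number of jumps. To our knowledge, $\mathcal R(V)$ has not been characterized in general, even up to powers of $\log n$.

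Our proofs borrow several ideas. Lemma 2.2 uses greedy clustering as in Mettu and Plaxton (2003), ball growing as in Leighton and Rao (1999), and duality between edge lengths and congestion as in Räcke (2008). Proposition 2.4 adapts Ledoux's (2003) truncation proof of the improved Sobolev inequality of Cohen et al. (1999). Multiscale measures of fit were combined with total variation by Davies and Kovac (2001) and by del Álamo, Li and Munk (2021), who also used interpolation inequalities. The main new step is to construct the required averaging operators on an arbitrary graph with no logarithmic loss.

## 2. Minimax risk and refinements of the fused lasso

### 2.1. The minimax risk

For a nonempty set $A\subseteq[n]$, let

$$\rho(A)=\frac{w(\partial A)}{\sqrt{|A|}}.$$

This is the seminorm of the unit vector $1_A/\sqrt{|A|}$. For $1\le k\le n$, define

$$\rho_k=\min\Big\{\max_{i\le k}\rho(A_i):\ A_1,\dots,A_k\subseteq[n]\text{ nonempty and disjoint}\Big\}.$$

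These are the multiway isoperimetric constants studied by Lee, Oveis Gharan and Trevisan (2014), with the volume replaced by the square root of the cardinality.

We use one classical result [Donoho and Johnstone (1994); for the nonasymptotic form, see Birgé and Massart (2001)]. In the Gaussian sequence model, the minimax squared error over $\{x\in\mathbb R^k:\|x\|_1\le r\}$ is within universal constants of

$$\psi(k,r)=\min\Big\{k\sigma^2,\ \sigma r\sqrt{\log(e+k\sigma/r)},\ r^2\Big\}.\tag{2.1}$$

We set $\psi(k,\infty)=k\sigma^2$.

**Theorem 2.1.** *For all weights $w$ and all $V,\sigma>0$,*

$$\mathcal R(V)\asymp\Phi(V):=\max_{1\le k\le n}\psi(k,V/\rho_k).$$

**Remarks.**

1. The constants do not depend on $n$, the degrees or the weights. The graph need not be connected.
2. The lower bound uses only signals that are constant on each of $k$ fixed disjoint sets and zero elsewhere. The theorem says that overlapping sets, unknown boundaries and the interaction of many scales never make the problem harder by more than a constant factor.

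### 2.2. Smoothers from isoperimetry

We need a substitute for local averaging. A *smoother* consists of nonnegative $n\times n$ matrices $K^{(1)},\dots,K^{(n)}$ and a matrix $F$ with entries in $[-1,1]$, such that:

- if $x_{u,m}$ is the sum of row $u$ of $K^{(m)}$, then every entry of that row is at most $x_{u,m}/m$;
- all row sums and column sums of $K=\sum_mK^{(m)}$ are at most $1$;
- $I-K=FD$.

Thus $K^{(m)}$ averages over at least $m$ vertices, and its row $u$ has Euclidean norm at most $x_{u,m}/\sqrt m$. The smoothers form a compact polytope described by $O(n^3)$ linear constraints.

A smoother has *load at most $\gamma$* if $\sum_u|F_{ue}|\le\gamma w_e$ for every $e$. In that case,

$$\|g-Kg\|_1\le\gamma\|g\|_w\qquad\text{for all }g\in\mathbb R^n.\tag{2.2}$$

Given a function $\varphi$, the *$\varphi$-cost* of the smoother is $\sum_{u,m}x_{u,m}\varphi(m)$. The load controls bias, and the cost charges for averages over few vertices.

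**Lemma 2.2.** *Let $\varphi:[1,\infty)\to[0,\infty)$ be nonincreasing and let $\gamma>0$. There is a smoother with load at most $700\gamma$ and $\varphi$-cost at most $700\,\Gamma$, where*

$$\Gamma=\max_{\mathcal A}\sum_{A\in\mathcal A}|A|\,\varphi\big(\max\{|A|,\gamma^2\rho(A)^2\}\big)$$

*and $\mathcal A$ ranges over families of disjoint nonempty subsets of $[n]$.*

We apply this lemma at many scales. The next lemma shows that the resulting families can be merged into one. Let $N(t)$ be the largest number of disjoint sets with $\rho(A)\le t$, so that $N(t)\ge k$ if and only if $\rho_k\le t$. Define $N_j(t)$ in the same way, using only sets with $2^j\le|A|<2^{j+1}$.

**Lemma 2.3.** *For every $t\ge0$, $\ \sum_{j\ge0}N_j(t)\le10\,N(6t)$.*

### 2.3. The multiscale fused lasso

In this subsection we rescale so that $\sigma=1$. Fix a target risk $R\ge1$, and put

$$\mathcal T=\big\{2^{-i}\sqrt R:\ 0\le i\le\lceil\log_2(30\sqrt n)\rceil\big\},\qquad
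\varphi_\tau(m)=m^{-1/2}e^{-\tau^2m/8}\,1\{\tau^2m\le R\}.$$

The estimator is obtained in two steps.

1. *Design step.* Find the smallest $\lambda\ge0$ for which there are smoothers $(K^{(m)}_\tau,F_\tau)$, $\tau\in\mathcal T$, with loads at most $\lambda/\tau$ and with $\varphi_\tau$-costs $c_\tau$ satisfying

$$\sum_{\tau\in\mathcal T}\tau c_\tau\le R.\tag{2.3}$$

   Call this value $\lambda_R$, and set $\lambda_R=\infty$ if there is none. This step does not use the data.

2. *Fitting step.* Let $\widetilde K_\tau=\sum_{m\le R/\tau^2}K^{(m)}_\tau$ and

$$Q(z)=\sum_{\tau\in\mathcal T}\tau\,\big\|(|\widetilde K_\tau z|-\tau)_+\big\|_1 .$$

   Compute

$$\widehat\mu^R\in\operatorname*{arg\,min}_{\mu\in\mathbb R^n}\big\{Q(y-\mu)+8\lambda_R\|\mu\|_w\big\}.\tag{2.4}$$

Both steps are linear programs of polynomial size. The estimator keeps the fused lasso penalty and replaces the sum of squares by a multiscale measure of fit. Its analysis rests on a deterministic inequality.

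**Proposition 2.4.** *If $\lambda_R<\infty$ and $\|z-z'\|_2\ge\sqrt R$, then*

$$\sqrt R\,\|z-z'\|_2\le60\big\{8\lambda_R\|z-z'\|_w+Q(z)+Q(z')\big\}.$$

**Theorem 2.5.** *Let $\sigma=1$. If $\lambda_R<\infty$, then for every $\mu^0$,*

$$\mathbb E\|\widehat\mu^R-\mu^0\|_2^2\le C\big(R+\lambda_R^2\|\mu^0\|_w^2/R\big).\tag{2.5}$$

*There is a universal constant $C_0\ge1$ such that $R\ge C_0\max\{\Phi(V),1\}$ implies $\lambda_R\le CR/V$. For such $R$, the risk of $\widehat\mu^R$ is at most $CR$ whenever $\|\mu^0\|_w\le V$.*

**Remarks.**

1. The procedure never computes the constants $\rho_k$.
2. When $R$ is a power of $4$, the only irrational coefficients introduced are the values of $\varphi_\tau$. They may be rounded up to powers of $2$, which changes only $C_0$.

### 2.4. How to choose $R$

We use the standard device of splitting a Gaussian observation. Draw an independent $\zeta\sim N(0,\sigma^2I)$ and put $y^\pm=y\pm\zeta$. These vectors are independent, with mean $\mu^0$ and noise variance $2\sigma^2$.

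Let $j_*=\lceil\log_4n\rceil$. For each $0\le j<j_*$ with $\lambda_{4^j}<\infty$, let $\widetilde\mu_j$ be $\sqrt2\sigma$ times the estimate (2.4) computed from $y^+/(\sqrt2\sigma)$ with $R=4^j$. Let $\widetilde\mu_{j_*}=y^+$. Define $\widehat\mu^{\rm A}$ as the candidate that minimizes $\|y^--\widetilde\mu_j\|_2^2+8\sigma^2j$.

**Theorem 2.6.** *For every $V>0$,*

$$\sup_{\|\mu^0\|_w\le V}\mathbb E\|\widehat\mu^{\rm A}-\mu^0\|_2^2\le C\{\mathcal R(V)+\sigma^2\}.$$

When there is no $\ell_1$ term, $\rho_1=0$ and $\mathcal R(V)\ge c\sigma^2$. A single polynomial-time procedure is then minimax up to a constant on every graph and at every radius.

### 2.5. The fused lasso itself

The same constants control the original estimator.

**Theorem 2.7.** *Let $0\le k<n$, $\rho_{k+1}>0$ and $C\sigma\log n/\rho_{k+1}\le\lambda<\infty$. For every $\mu^0$,*

$$\mathbb E\|\widehat\mu^{\rm FL}_\lambda-\mu^0\|_2^2\le\inf_{\mu}\big\{\|\mu-\mu^0\|_2^2+4\lambda\|\mu\|_w\big\}+C\sigma^2(k+1).\tag{2.6}$$

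*Consequently, for all weights and all $V>0$,*

$$\inf_{0\le\lambda\le\infty}\ \sup_{\|\mu^0\|_w\le V}\mathbb E\|\widehat\mu^{\rm FL}_\lambda-\mu^0\|_2^2\le C\,\mathcal R(V)\log n.\tag{2.7}$$

The logarithm cannot be reduced, even if $\lambda$ is chosen with knowledge of both the signal and the noise.

**Theorem 2.8.** *Let $\sigma=1$. For infinitely many $n$, there are a connected weighted graph on $[n]$, with no $\ell_1$ term, and a signal with $\|\mu^0\|_w=1$, such that*

$$\mathcal R(1)\le C\qquad\text{and}\qquad\mathbb E\inf_{0\le\lambda\le\infty}\|\widehat\mu^{\rm FL}_\lambda-\mu^0\|_2^2\ge c\log n.$$

## 3. Sieves and grids

We first consider the sieve of Rinaldo (2009), without its bound on the supremum norm:

$$\mathcal C(L,T)=\Big\{\mu:\ \|\mu\|_1\le L,\ \sum_{u=2}^n|\mu_u-\mu_{u-1}|\le T\Big\}.$$

The two constraints interact when $T\le L\le nT$.

**Corollary 3.1.** *If $0<T\le L\le nT$, the minimax risk over $\mathcal C(L,T)$ is within universal constants of*

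$$\min\Big\{n\sigma^2,\ \ \sigma^{4/3}(nT^2)^{1/3},\ \ \sigma\sqrt{LT\log\big(e+\sigma nT^{1/2}L^{-3/2}\big)},\ \ LT\Big\}.$$

**Corollary 3.2.** *On the grid $[b]^d$ with unit weights, $d\ge2$ and $n=b^d$, the risk $\mathcal R(V)$ is within constants depending only on $d$ of*

$$\sigma^2+\min\Big\{n\sigma^2,\ \sigma V\sqrt{\log(e+n\sigma/V)},\ V^2\Big\}.$$

**Remarks.**

1. Corollary 3.1 gives the sharp joint rate left open in Remark 4 after Theorem 3.1 of Rinaldo (2009). The smaller of the two separate rates is not sharp. For $\sigma=T=1$ and $L=n^{1/3}$, each constraint alone gives risk of order at least $n^{1/3}$. Together they give $n^{1/6}\sqrt{\log n}$.
2. Corollary 3.2 matches the lower bound of Sadhanala, Wang and Tibshirani (2016). For $d=2$, the upper bound of Hütter and Rigollet (2016) has $\log n$ in place of the square root. The sharp planar rate can also be obtained from the Haar coefficient estimates of Cohen et al. (1999). Here it follows from the isoperimetric inequality alone.

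## 4. Discussion and future directions

The difficulty of total variation denoising on a graph is determined by how many disjoint sets have a boundary that is small relative to the square root of their size. The fused lasso exploits this structure up to a logarithm, and a change in the measure of fit removes the logarithm.

Several questions remain. Our constants are large and the design step is expensive, so a nearly linear-time minimax estimator would be valuable. Theorem 2.8 concerns a radius at which the minimax risk is of order $\sigma^2$, and we have not determined the worst loss of the fused lasso when the risk is much larger. Finally, our truncation argument is specific to first differences, and we do not know an analogue of Theorem 2.1 for higher-order trend filtering.

## APPENDIX: PROOFS

By scaling, we take $\sigma=1$ throughout. We write $R_0=\max\{\Phi(V),1\}$.

**Lemma A.1.** *If $0\le x<\sqrt{R_0}$, then $N(xV/R_0)\le R_0e^{x^2}$.*

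**Proof.** Let $k=N(xV/R_0)$. We may assume $k>R_0$. Put $x'=R_0\rho_k/V\le x$. The first and third terms in $\psi(k,V/\rho_k)$ exceed $R_0$, whereas their minimum with the second does not. Hence $x'>0$ and

$$\log(e+kx'/R_0)\le x'^2.$$

This gives $x'\ge1$, and then $k\le R_0e^{x^2}$. □

**Proof of Lemma 2.2.** Assign a length $a_e\ge0$ to every pair, and put $W=\sum_ew_ea_e$. We will construct a smoother, depending on $a$, for which

$$\varphi\text{-cost}+\sum_ea_e\sum_u|F_{ue}|-700\gamma W\le700\,\Gamma.\tag{A.1}$$

The left side is linear in $a$. It is convex and continuous in the smoother, which ranges over a compact convex set. By the minimax theorem, a single smoother then satisfies (A.1) for all $a\ge0$. Taking $a=0$ bounds its cost, and letting one $a_e$ tend to infinity bounds its load.

Let $d$ be the shortest-path pseudometric on $\{0,\dots,n\}$ defined by $a$, and let $B(u,t)$ denote a closed ball. We use the conventions $|B|=\infty$ if $0\in B$, and $\varphi(\infty)=0$. Define

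$$r(u)=\min\{t\ge0:\ t\ge\varphi(|B(u,t)|)\}.$$

The minimum exists because $t\mapsto|B(u,t)|$ is a right-continuous step function. We have $r(0)=0$. Since $B(v,r(u)+d(u,v))\supseteq B(u,r(u))$,

$$r(v)\le r(u)+d(u,v).\tag{A.2}$$

*Step 1: a partition.* Scan the vertices in order of increasing $r$, starting with $0$. Declare $u$ a center if every earlier center is at distance greater than $2r(u)$. Assign each vertex $u$ to a nearest center $z(u)$. Then $d(u,z(u))\le2r(u)$, and (A.2) gives $r(z(u))\le3r(u)$.

Distinct centers satisfy $d(z,z')>2\max\{r(z),r(z')\}$. Hence the cluster $P$ of a center $z$ contains $B(z,r(z))$, and

$$\varphi(|P|)\le r(z)\le3r(u)\qquad\text{for all }u\in P.$$

If $u\in P$ and $0\notin P$, let row $u$ of $K^{(|P|)}$ be uniform on $P$. Let all other rows vanish. Then $g_u-(Kg)_u$ is the average of $g_u-g_v$ over $v\in P$, or is $g_u-g_0$ if $0\in P$. Expanding these differences along simple shortest paths defines $F$.

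By the triangle inequality, a cluster with center $z$ contributes at most $2\sum_{u\in P}d(u,z)$ to $\sum_ea_e\sum_u|F_{ue}|$. Therefore

$$\varphi\text{-cost}+\sum_ea_e\sum_u|F_{ue}|\le7\sum_ur(u).\tag{A.3}$$

*Step 2: a scale of bounded growth.* For $u$ with $r(u)>0$, put $m(u)=|B(u,r(u)/2)|$. The definition of $r$ gives

$$r(u)<2\varphi(m(u)).\tag{A.4}$$

In particular, $m(u)$ is finite. Let $s(u)$ be the first number $s$ in the sequence $4^{-i}r(u)/2$, $i\ge0$, for which

$$|B(u,s/4)|\ge|B(u,s)|/16.$$

It exists because balls are nonempty. Put $b(u)=|B(u,s(u))|$. Each earlier step divided the radius by $4$ and the cardinality by more than $16$. Hence

$$\frac{s(u)}{\sqrt{b(u)}}\ge\frac{r(u)}{2\sqrt{m(u)}}.\tag{A.5}$$

Scanning these vertices in order of decreasing $s$, greedily select a set $Z$ for which the balls $B(z,s(z)/2)$, $z\in Z$, are disjoint. Every $u$ with $r(u)>0$ lies in $B(z,s(z))$ for some $z\in Z$. For that $z$, (A.2) gives $r(u)\le3r(z)/2$. Thus

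$$\sum_ur(u)\le\frac32\sum_{z\in Z}r(z)b(z).\tag{A.6}$$

*Step 3: disjoint sets.* Among the balls $B(z,t)$ with $s(z)/4\le t\le s(z)/2$, let $A_z$ have the smallest boundary weight. These sets are disjoint and avoid $0$. They satisfy $b(z)/16\le|A_z|\le m(z)$.

An edge $e$ belongs to $\partial B(z,t)$ for a set of $t$ of measure at most $a_e$. For $t\le s(z)/2$, this requires an endpoint in $B(z,s(z)/2)$, which happens for at most two $z\in Z$. Integrating over $t$ gives

$$\sum_{z\in Z}s(z)\,w(\partial A_z)\le8W.\tag{A.7}$$

Fix $z$ and drop it from the notation. By (A.5),

$$s\,w(\partial A)\ge\frac{\rho(A)s\sqrt b}{4}\ge\frac{\rho(A)\,rb}{8\sqrt m}.$$

If $m\le\gamma^2\rho(A)^2$, it follows that $rb\le8\gamma s\,w(\partial A)$. Otherwise, (A.4) gives

$$rb\le32|A|\,\varphi\big(\max\{|A|,\gamma^2\rho(A)^2\}\big).$$

Summing and using (A.7), we get $\sum_zr(z)b(z)\le64\gamma W+32\Gamma$. By (A.6), the right side of (A.3) is at most $672\gamma W+336\Gamma$. This proves (A.1). □

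**Proof of Lemma 2.3.** For each $j$, take a family attaining $N_j(t)$, and call $j$ the class of its members. Keep only the classes in one residue modulo $5$, chosen so that the number $M$ of remaining sets is at least $\frac15\sum_jN_j(t)$.

For each remaining set $A$, let $A'$ be obtained by deleting from $A$ all remaining sets of lower class. The sets $A'$ are disjoint. Since sets of one class are disjoint, a set $B$ removes at most $|B|$ vertices from each higher class. Therefore

$$\sum_A\frac{|A\setminus A'|}{|A|}\le2M\sum_{i\ge1}2^{-5i}=\frac{2M}{31}.$$

An edge of $\partial A'\setminus\partial A$ belongs to $\partial B$ for some $B$ of lower class, and its endpoint outside $B$ lies in $A$. Given $B$ and the edge, at most one $A$ in each class has this property. Hence

$$\sum_A\frac{w(\partial A')}{\sqrt{|A|}}\le Mt\Big(1+\sqrt2\sum_{i\ge1}2^{-5i/2}\Big)\le\frac43Mt.$$

So at most $4M/31$ sets have $|A'|<|A|/2$, and at most $M/3$ have $w(\partial A')>4t\sqrt{|A|}$. At least $M/2$ sets have neither property. Each of them satisfies $\rho(A')\le4\sqrt2\,t\le6t$. □

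**Proof of Proposition 2.4.** Put $h=z-z'$. Since $Q$ is convex and $Q(0)=0$, we have $Q(tz)\le tQ(z)$ for $0\le t\le1$. Scaling $z$ and $z'$ by $\sqrt R/\|h\|_2$, we may therefore assume that $\|h\|_2^2=R$.

Fix $\tau\in\mathcal T$, and define

$$g_\tau=\operatorname{sgn}(h)\min\{(|h|-\tau)_+,255\tau\},\qquad p_\tau=(|h|-256\tau)_+.$$

Then $|h-g_\tau|\le\tau+p_\tau$. For $m>R/\tau^2$, the Cauchy–Schwarz inequality gives $|(K_\tau^{(m)}h)_u|\le x_{u,m}\tau$. Hence $|(K_\tau-\widetilde K_\tau)h|\le\tau$, and coordinatewise

$$|g_\tau|\le4\tau+|g_\tau-K_\tau g_\tau|+(|\widetilde K_\tau z|-\tau)_++(|\widetilde K_\tau z'|-\tau)_++K_\tau p_\tau .$$

We have $(|g_\tau|-4\tau)_+=(|h|-5\tau)_+-p_\tau$ and $\|K_\tau p_\tau\|_1\le\|p_\tau\|_1$. Sum over the coordinates, multiply by $\tau$, and sum over $\tau$. By (2.2),

$$\sum_\tau\tau\|(|h|-5\tau)_+\|_1-2\sum_\tau\tau\|p_\tau\|_1\le\lambda_R\sum_\tau\|g_\tau\|_w+Q(z)+Q(z').\tag{A.8}$$

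The scalar map defining $g_\tau$ fixes $0$ and has derivative $1\{\tau<|x|<256\tau\}$ almost everywhere. These derivatives sum to at most $8$, so $\sum_\tau\|g_\tau\|_w\le8\|h\|_w$.

It remains to bound the left side of (A.8) from below. A geometric sum gives $\sum_\tau\tau(|x|-256\tau)_+\le x^2/128$. The subtracted term is thus at most $R/64$.

The coordinates with $|h_u|\ge\frac12\sqrt{R/n}$ contribute at least $3R/4$ to $\|h\|_2^2$. For each of them, some $\tau\in\mathcal T$ lies in $(|h_u|/15,\,2|h_u|/15]$. For this $\tau$, we have $\tau(|h_u|-5\tau)\ge2h_u^2/45$. The left side of (A.8) is therefore at least $R/30-R/64\ge R/60$. □

**Proof of Theorem 2.5.** *Step 1: the risk bound.* Apply Proposition 2.4 with $z=\varepsilon$ and $z'=y-\widehat\mu^R$. The triangle inequality and the optimality of $\widehat\mu^R$ give

$$\|\widehat\mu^R-\mu^0\|_2\le\max\Big\{\sqrt R,\ \frac{120}{\sqrt R}\big(Q(\varepsilon)+8\lambda_R\|\mu^0\|_w\big)\Big\}.$$

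For (2.5), it suffices to show that $\mathbb EQ(\varepsilon)^2\le9R^2$.

Let $Q^\circ(z)=\sum_\tau\tau\|(|\widetilde K_\tau z|-\tau/2)_+\|_1$, so that $Q\le Q^\circ$. A standard normal variable $\xi$ satisfies $\mathbb E(|\xi|-t)_+\le e^{-t^2/2}$ for $t\ge0$. Since $\sum_mx_{u,m}\le1$,

$$\mathbb E\big(|(\widetilde K_\tau\varepsilon)_u|-\tau/2\big)_+\le\sum_{m\le R/\tau^2}\mathbb E\big(|(K^{(m)}_\tau\varepsilon)_u|-x_{u,m}\tau/2\big)_+\le\sum_mx_{u,m}\varphi_\tau(m).$$

Thus $\mathbb EQ^\circ(\varepsilon)\le R$ by (2.3).

Almost everywhere, $|\partial Q/\partial z_v|\le\sum_\tau\tau\alpha_{\tau,v}$, where

$$\alpha_{\tau,v}=\sum_u(\widetilde K_\tau)_{uv}\,1\{|(\widetilde K_\tau z)_u|>\tau\}\in[0,1].$$

Expanding the square and using $\sum_{\tau'\le\tau}\tau'\le2\tau$, we obtain

$$\|\nabla Q(z)\|_2^2\le4\sum_{\tau,v}\tau^2\alpha_{\tau,v}\le4\sum_\tau\tau^2\,\big|\{u:|(\widetilde K_\tau z)_u|>\tau\}\big|\le8Q^\circ(z).$$

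The Gaussian Poincaré inequality now gives $\mathbb EQ(\varepsilon)^2\le R^2+8R\le9R^2$.

*Step 2: the bound on $\lambda_R$.* Let $R\ge R_0$ and $\Lambda=48\sqrt{RR_0}/V$. For each $\tau$, apply Lemma 2.2 with $\varphi_\tau$ and $\gamma=\Lambda/\tau$. The loads are at most $700\Lambda/\tau$, and $700\Lambda\le CR/V$. We must check (2.3).

Let $X$ be a standard exponential variable, and put $U=\min\{4\sqrt X,\sqrt R\}/\Lambda$. Then $\mathbb P(U\ge t)=e^{-\Lambda^2t^2/16}1\{\Lambda^2t^2\le R\}$ for $t\ge0$, and so

$$\tau|A|\,\varphi_\tau\big(\max\{|A|,\gamma^2\rho(A)^2\}\big)\le\tau\sqrt{|A|}\,e^{-\tau^2|A|/16}\,\mathbb P(U\ge\rho(A)).$$

Grouping the members of a disjoint family by size, we find

$$\tau c_\tau\le700\sum_j\tau2^{(j+1)/2}e^{-\tau^22^j/16}\,\mathbb EN_j(U).$$

For each $j$, the coefficients have a universally bounded sum over the geometric sequence $\mathcal T$. Lemma 2.3 therefore gives $\sum_\tau\tau c_\tau\le C\,\mathbb EN(6U)$.

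The number $x=6UR_0/V$ is at most $\min\{\sqrt X/2,\sqrt{R_0}/8\}$. By Lemma A.1,

$$\mathbb EN(6U)\le R_0\,\mathbb Ee^{X/4}=4R_0/3.$$

Hence $\sum_\tau\tau c_\tau\le C_0R_0$ for a universal $C_0\ge1$, and (2.3) holds when $R\ge C_0R_0$. □

**Proof of Theorem 2.1.** Let $A_1,\dots,A_k$ attain $\rho_k$. The map $x\mapsto\sum_ix_i1_{A_i}/\sqrt{|A_i|}$ is a Euclidean isometry. It sends the $\ell_1$ ball of radius $V/\rho_k$ into $\{\|\mu\|_w\le V\}$. By sufficiency and (2.1), $\mathcal R(V)\ge c\,\psi(k,V/\rho_k)$ for every $k$.

If $\Phi(V)\ge1$, the upper bound follows from Theorem 2.5 with $R=C_0\Phi(V)$.

If $\Phi(V)<1$, the term $k=1$ shows that $V<\rho_1$ and $\Phi(V)\ge V^2/\rho_1^2$. With $A_t=\{u:|\mu_u|>t\}$, every $\mu$ satisfies

$$\|\mu\|_2\le\int_0^\infty\sqrt{|A_t|}\,dt\le\frac1{\rho_1}\int_0^\infty w(\partial A_t)\,dt\le\frac{\|\mu\|_w}{\rho_1}.$$

So the zero estimator has risk at most $\Phi(V)$. □

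**Proof of Theorem 2.6.** Condition on $y^+$. Put $h_j=\widetilde\mu_j-\mu^0$ and

$$Y_j=2\langle y^--\mu^0,h_j\rangle-\|h_j\|_2^2/2.$$

Since $y^--\mu^0\sim N(0,2I)$, we have $\mathbb Ee^{Y_j/8}=1$. Jensen's inequality gives

$$\mathbb E\max_j(Y_j-8j)\le8\log\sum_{j\ge0}e^{-j}\le4.$$

For every candidate $j$, the definition of $\widehat\mu^{\rm A}$ implies

$$\tfrac12\|\widehat\mu^{\rm A}-\mu^0\|_2^2\le\|h_j\|_2^2-2\langle y^--\mu^0,h_j\rangle+8j+\max_i(Y_i-8i).$$

The unconditional risk is therefore at most $2\mathbb E\|h_j\|_2^2+16j+8$.

Let $j$ be the smallest integer with $4^j\ge C_0R_0$. If $j<j_*$, Theorem 2.5 applies to $y^+/\sqrt2$, whose mean has seminorm at most $V$. The bound above is then at most $CR_0$. If $j\ge j_*$, then $n\le4C_0R_0$, and the candidate $y^+$ gives the same conclusion. Theorem 2.1 completes the proof. □

**Proof of Theorem 2.7.** *Step 1: a decomposition of the noise.* Put $t=\rho_{k+1}/7$. By Lemma 2.3, $\sum_jN_j(t)\le10k$.

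Let $q=\lfloor\log_2n\rfloor+1$. For $1\le i\le q$, apply Lemma 2.2 with $\varphi(m)=1\{m<2^i\}$ and $\gamma=2^{i/2}/t$. Write the resulting matrix as $K_i=E_i+P_i$, where $E_i$ collects the terms with $m<2^i$. Then $P_q=0$, the entries of $P_i$ are at most $2^{-i}$, and

$$\sum_{u,v}(E_i)_{uv}\le700\sum_{j<i}2^{j+1}N_j(t).\tag{A.9}$$

Let $M_1=I$ and $M_i=P_1\cdots P_{i-1}$. These matrices are nonnegative, with row and column sums at most $1$ and entries at most $2^{1-i}$. Hence, for every vector $f$,

$$\|M_if\|_1\le\|f\|_1,\qquad\|M_if\|_\infty\le2^{1-i}\|f\|_1.\tag{A.10}$$

Telescoping gives $I=\sum_iM_i(I-P_i)=\sum_iM_i(F_iD+E_i)$. Thus, for every $h$,

$$\langle\varepsilon,h\rangle=\sum_eZ_e(Dh)_e+\langle\eta,h\rangle,\tag{A.11}$$

where, writing $f_{i,e}$ for column $e$ of $F_i$,

$$Z_e=\Big\langle\varepsilon,\sum_iM_if_{i,e}\Big\rangle,\qquad\eta=\sum_iE_i^\top M_i^\top\varepsilon.$$

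*Step 2: bounds on the two parts.* The load bound says that $\|f_{i,e}\|_1\le700\cdot2^{i/2}w_e/t$. By (A.10), for $i\le i'$,

$$|\langle M_if_{i,e},M_{i'}f_{i',e}\rangle|\le C\,2^{(i-i')/2}w_e^2/t^2.$$

Hence $\operatorname{Var}Z_e\le Cq\,w_e^2/t^2$. There are at most $n^2$ pairs $e$. If the constant in the condition on $\lambda$ is large enough, the event $\Omega=\{|Z_e|\le\lambda w_e\text{ for all }e\}$ therefore has probability at least $1-n^{-2}$.

By (A.10), each coordinate of $M_i^\top\varepsilon$ has variance at most $2^{1-i}$. With $\beta_{i,v}=\sum_u(E_i)_{uv}\in[0,1]$, we get

$$\mathbb E\eta_v^2\le\Big(\sum_i\beta_{i,v}2^{(1-i)/2}\Big)^2\le C\sum_i2^{-i}\beta_{i,v}.$$

Summing over $v$ and using (A.9) gives $\mathbb E\|\eta\|_2^2\le C\sum_jN_j(t)\le Ck$.

*Step 3: conclusion.* Write $\widehat\mu=\widehat\mu^{\rm FL}_\lambda$. Strong convexity of (1.1) gives, for every $\mu$,

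$$\|\widehat\mu-\mu^0\|_2^2+\|\widehat\mu-\mu\|_2^2\le\|\mu-\mu^0\|_2^2+2\langle\varepsilon,\widehat\mu-\mu\rangle+2\lambda\|\mu\|_w-2\lambda\|\widehat\mu\|_w.$$

On $\Omega$, (A.11) then yields

$$\|\widehat\mu-\mu^0\|_2^2\le\|\mu-\mu^0\|_2^2+4\lambda\|\mu\|_w+\|\eta\|_2^2.$$

Off $\Omega$, the same inequality holds with $\varepsilon$ in place of $\eta$. Also, $\mathbb E[\|\varepsilon\|_2^21_{\Omega^c}]\le\sqrt3$ by Cauchy–Schwarz. This proves (2.6).

For (2.7), suppose first that $\Phi(V)<1$. Then $\lambda=\infty$ gives the zero estimator, whose risk is at most $\Phi(V)$. Otherwise, let $k=N(V/(2R_0))$, which is at most $2R_0$ by Lemma A.1. If $k=n$, take $\lambda=0$. If $k<n$, then $\rho_{k+1}>V/(2R_0)$, and we apply (2.6) with $\mu=\mu^0$ and $\lambda=CR_0\log n/V$. In each case the risk is at most $C\Phi(V)\log n$. □

**Proof of Theorem 2.8.** We use a variant of the diamond graphs of Newman and Rabinovich (2003). Each graph $H_j$ has a first and a second terminal, and $H_0$ is one edge of weight $1$. The graph $H_j$ has a *hub of level $j$*. Four copies of $H_{j-1}$ run from the first terminal to this hub, and four more run from the hub to the second terminal. By induction, any cut separating the terminals of $H_j$ has weight at least $4^j$.

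Take $H_J$ with $J$ large. Replace each hub of level $j$ by a path on $16^j$ vertices, and attach the old edges to one of them. The hubs in a copy of $H_j$ then contain fewer than $2\cdot16^j$ vertices in total. Join a new vertex $v_*$ to the second terminal of $H_J$ by an edge of weight $J^{-1/2}$. Let $n$ be the total number of vertices, so that $\log n\asymp J$. Give weight $n$ to the edges inside hubs. Finally, put $\mu^0=\sqrt J\,1_{\{v_*\}}$, so that $\|\mu^0\|_w=1$.

*The minimax risk.* Let $A$ be a nonempty set avoiding $v_*$ and both terminals. If $A$ splits a hub, then $\rho(A)\ge1$.

Otherwise, consider the copies of the graphs $H_j$ that are maximal under inclusion among those whose top hub lies in $A$. They are edge-disjoint, their hubs cover $A$, and their terminals lie outside $A$. A copy of level $j$ contributes at least $8\cdot4^{j-1}$ to $w(\partial A)$ and at most $2\cdot16^j$ to $|A|$. Again $\rho(A)\ge1$.

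Thus $\rho_4\ge1$ and $\Phi(1)\le3$. By Theorem 2.1, $\mathcal R(1)\le C$.

*A set aligned with the noise.* Write $\varepsilon(S)=\sum_{u\in S}\varepsilon_u$. Let $X_j$ be the maximum of $\varepsilon(S)$ over unions $S$ of hubs of $H_j$ such that $S$, together with the first terminal, has boundary weight $4^j$ in $H_j$. Then $X_0=0$.

If the noise sum on the top hub is negative, use the maximizers in the first four copies. Otherwise, take the top hub, all hubs of the first four copies, and the maximizers in the last four. This sign is independent of the noise in the eight copies, so

$$\mathbb EX_j\ge4\,\mathbb EX_{j-1}+4^j/\sqrt{2\pi}.$$

Hence $\mathbb EX_J\ge J4^J/\sqrt{2\pi}$. The Poincaré inequality gives $\operatorname{Var}X_J\le2\cdot16^J$. With probability tending to $1$, there is therefore a set $A$, not containing $v_*$, with

$$w(\partial A)=4^J,\qquad|A|\le2\cdot16^J,\qquad\varepsilon(A)\ge J4^J/4.$$

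Also $|\varepsilon_{v_*}|\le\sqrt J/16$ with probability tending to $1$. We work on these two events and write $\widehat\mu=\widehat\mu^{\rm FL}_\lambda$.

*The case $\lambda\le J/8$.* Summing the subgradient equations of (1.1) over $A$ gives

$$\sum_{u\in A}\widehat\mu_u\ge\varepsilon(A)-\lambda w(\partial A)\ge J4^J/8.$$

Since $\mu^0$ vanishes on $A$, the loss is at least $J^2/128$.

*The case $\lambda>J/8$.* If $\widehat\mu_{v_*}$ does not exceed the fitted value at its neighbor, these two coordinates contribute at least $J/2$ to the loss. Otherwise, the subgradient equation gives $\widehat\mu_{v_*}=y_{v_*}-\lambda/\sqrt J$, and the loss is at least $J/256$.

For large $J$, the loss is thus at least $J/256$ for all $\lambda$ simultaneously, with probability at least $1/2$. □

**Proof of Corollary 3.1.** Give weight $1/T$ to the edges of the path and $1/L$ to the edges at $0$. Then $\mathcal C(L,T)$ lies between the $\|\cdot\|_w$ balls of radii $1$ and $2$. Since $\Phi(2)\le4\Phi(1)$, it suffices to evaluate $\Phi(1)$.

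Put $r=\sqrt{LT}$ and $k_0=nT/L\in[1,n]$. A proper subset of size $m$ has

$$\rho(A)\ge\frac1{T\sqrt m}+\frac{\sqrt m}{L}\ge\frac2r,$$

and $\rho([n])=\sqrt{k_0}/r\ge1/r$. Among $k\ge2$ disjoint sets, one has size at most $n/k$, so $\rho_k\ge\sqrt{k/k_0}/r$. Intervals of length $\lfloor\min\{L/T,n/k\}\rfloor$ attain these bounds up to a constant. Hence

$$1/\rho_k\asymp r_k:=r\min\{1,\sqrt{k_0/k}\}.$$

If $r\le k_0$, the maximum of $\psi(k,r_k)$ is attained up to a constant at $k=\lfloor k_0\rfloor$. In this case $r\sqrt{\log(e+k_0/r)}\le C(k_0r^2)^{1/3}\le Ck_0\le Cn$.

If $r>k_0$, put $k_1=(k_0r^2)^{1/3}$. Then $\psi(k,r_k)=k$ for $k\le k_1$, and $\psi(k,r_k)\le Ck_1$ for $k>k_1$. In this case $k_1\le r\le r^2$.

In both cases,

$$\Phi(1)\asymp\min\Big\{n,\ (k_0r^2)^{1/3},\ r\sqrt{\log(e+k_0/r)},\ r^2\Big\}.$$

Substituting $k_0r^2=nT^2$ and $k_0/r=nT^{1/2}L^{-3/2}$ gives the claim. □

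**Proof of Corollary 3.2.** The edge-isoperimetric inequality of Bollobás and Leader (1991) implies that $w(\partial A)\ge|A|^{1-1/d}$ whenever $|A|\le n/2$. Of any two disjoint sets, one has at most $n/2$ vertices. Singletons have $\rho\le2d$. Hence $1\le\rho_k\le2d$ for $k\ge2$, while $\rho_1=0$. Theorem 2.1 gives the result. □
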